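\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{letteredthm}{Theorem}
\renewcommand{\theletteredthm}{\Alph{letteredthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem*{defin*}{Definition}
\numberwithin{equation}{section}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bk{{\mathbf k}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\area{{\mathrm{Area}}}
\def\rad{{\mathrm{Rad}}}
\def\Hom{{\mathrm{Hom}}}
\def\MS{{\mathrm{SS}}}
\def\dMS{{\dot{\mathrm{SS}}}}
\def\ms{{\mathrm{ss}}}

\begin{document}

\title{Jordan curves inscribe rectangles of prescribed area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Jordan curve of inradius $r$ inscribes a rectangle of area $S$ for every $0<S\le 2r^2$.
No regularity is assumed, and the interval is optimal.
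The proof punctures the plane inside the curve and uses microlocal sheaves to cancel the degenerate rectangles, so that the inscriptions it produces cannot shrink to a point.
\end{abstract}

\maketitle

\section{Introduction.}

Toeplitz conjectured in 1911 that some four points of any Jordan curve span a square; see \cite{matschke} for the history.
Our subject is a question of the same kind:
\begin{center}
{\em Which rectangles can be found on a Jordan curve that is merely continuous?}
\end{center}

\noindent
A subset of $\bC$ {\em inscribes} a rectangle if it contains its four vertices, which are required to be distinct.
The {\em radius} of a rectangle is half the length of a diagonal.
A rectangle has {\em angle} $\theta\in(0,\pi)$, or is a {\em $\theta$-rectangle}, if its diagonals cross at the angles $\theta$ and $\pi-\theta$.
For a Jordan curve $\gamma$, we write $\area(\gamma)$ for the area of its interior and $\rad(\gamma)$ for half of its diameter.
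Its {\em inradius} is the radius of a largest open disc in its interior.

\subsection{Intervals of rectangles and shrinkout.}
Greene and Lobb used symplectic geometry to show that a smooth Jordan curve inscribes rectangles of every angle \cite{GL1}.
The obstacle to extending this by approximation is what they call {\em shrinkout}: rectangles on the approximating curves may converge to a point.
They later overcame it for curves of finite length.

\begin{thm}[{\cite[Theorem A]{GL3}}]
\label{thm:GL}
For a rectifiable Jordan curve $\gamma$, the angles of the inscribed rectangles include an interval of length $\area(\gamma)/\rad(\gamma)^2$ or more.
\end{thm}

Asano and Ike enlarged the interval to $(0,\pi)$ and the class of curves to the {\em Liouville regular} ones \cite{AI1}.
That class contains the curves of finite $p$-variation with $p<2$ and the boundaries of H\"older domains \cite{AI2,LP}.
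In all of this work, regularity serves to show that a small rectangle has small symplectic action.

For an arbitrary Jordan curve, Vaughan found one inscribed rectangle \cite{meyerson}, and Schwartz found connected families of them \cite{schwartz}.
More recently, Greene and Lobb showed that the angles fill a set of measure at least $\area(\gamma)/\rad(\gamma)^2$ \cite{GL4}.
None of these results allows the angle or the area of the rectangle to be named in advance.
The last one yields a rectangle of area at least a constant times $\area(\gamma)^2/\rad(\gamma)^2$, a bound that degenerates when the curve grows long, thin arms.

\subsection{Prescribing the area.}
We obtain an explicit interval of rectangles on every Jordan curve by measuring them with area in place of angle.

\begin{letteredthm}
\label{thm:area}
A Jordan curve of inradius $r$ inscribes a rectangle of area $S$ for every $S\in(0,2r^2]$.
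\end{letteredthm}

\noindent
The interval cannot be enlarged, since it is exactly the set of areas of the rectangles inscribed in a circle of radius $r$.
We can also control the two side lengths at once.
To {\em stretch} a rectangle is to lengthen one pair of opposite sides, possibly by nothing.

\begin{letteredthm}
\label{thm:stretch}
Let $\gamma$ be a Jordan curve of inradius $r$.
Let $Q$ be a rectangle of angle $\theta\le\pi/2$ and radius at most $r\cdot\min\{1,2/(\pi-\theta)\}$.
Then $\gamma$ inscribes a rectangle congruent to a stretch of $Q$.
\end{letteredthm}

\noindent
The circle shows that the bound on the radius is optimal for $\pi-2\le\theta\le\pi/2$.
Taking $Q$ to be a square, we find that every Jordan curve inscribes a rectangle whose {\em shorter} side has length $\sqrt2\,r$.

\subsection{Profiles.}
Both theorems come from one statement, in which the angle of the rectangle is a prescribed function of its radius.

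\begin{defin*}[Profile]
A {\em profile} consists of a number $x_0>0$ and continuous functions $\alpha,\beta\colon[0,\infty)\to(0,\pi)$ such that $\alpha+\beta\le\pi$, with equality on $[0,x_0]$.
Its {\em speed} is $\sup_x x\cdot\max\{\alpha(x),\beta(x)\}$.
\end{defin*}

\begin{letteredthm}
\label{thm:profile}
Let $K\subset\bC$ be compact, and suppose that a bounded component of $\bC\setminus K$ contains the open disc of radius $r$ about a point $c$.
Let $(x_0,\alpha,\beta)$ be a profile of speed at most $2r$.
Then $K$ inscribes a rectangle of some radius $x$ and of angle $\alpha(x)$ or $\beta(x)$, such that either $x\ge x_0$ or the closed disc circumscribed about the rectangle contains $c$.
\end{letteredthm}

\noindent
Consequently, Theorems \ref{thm:area} and \ref{thm:stretch} hold for all such sets $K$; compare the existence theorem for plane separating continua in \cite{MV}.
Theorem \ref{thm:profile} also produces intervals of angles without any regularity.

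\begin{cor*}
Let $\gamma$ be a Jordan curve of inradius $r$, and put $\theta_0=2r/\rad(\gamma)$.
\begin{enumerate}
\item
Let $0<\theta\le\min\{\theta_0,\pi/2\}$.
Either $\gamma$ inscribes a $\theta$-rectangle, or for every $x\in(0,r]$ it inscribes a rectangle of radius $x$ with angle in $[\theta,\pi/2]$.
\item
If $\theta_0\ge\pi/2$, then $\gamma$ inscribes a $\theta$-rectangle for every $\theta\in[\pi-\theta_0,\theta_0]$.
\end{enumerate}
\end{cor*}

\noindent
The case $\theta=\pi/2$ of (2) already follows from Matschke's theorem on curves in an annulus \cite{matschke}.

\subsection{Overview of the proof.}
We start from the point of view of \cite{GL1,GL3}.
The Hamiltonian $\frac14|z-w|^2$ rotates the chord $(z,w)$ about its midpoint, so its trajectories with both ends on $\gamma\times\gamma$ sweep out inscribed rectangles.
A half turn gives the {\em swap} $\sigma(z,w)=(w,z)$.

In Section \ref{sec:puncture} we delete a point inside $\gamma$ and give the resulting end infinite area.
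The torus $\gamma\times\gamma$ becomes Hamiltonian isotopic to the zero section of $T^*T^2$.
The swap is no longer isotopic to the identity, but it still agrees with a Hamiltonian half turn on an open set $U$ of short chords.
The bound on the speed keeps every relevant trajectory away from the puncture.

In Section \ref{sec:sheaves} we represent the swap and the half turn by sheaves, and construct a morphism between them which is microlocally invertible over $U$.
Its cone has non-zero cohomology, which forces a trajectory to exist.
The cone has no microsupport over $U$, so this trajectory is not that of a small rectangle.
Shrinkout is thereby excluded with no estimate on the action.
Section \ref{sec:inscriptions} passes to the limit and deduces the stated results.

The use of sheaves to detect Lagrangian intersections goes back to Tamarkin \cite{tamarkin} and Guillermou--Kashiwara--Schapira \cite{GKS}, and Asano and Ike introduced it to peg problems \cite{AI1}.
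Our cone is a sheaf counterpart of Lagrangian surgery along the diagonal, a device used for smooth curves in \cite{GL2}.
Floer theory for curves in a cylinder appears in Hugelmeyer's solution of the periodic square peg problem \cite{hugelmeyer}.

\subsection{Prescribing the angle.}
One would most like to know that the stretching in Theorem \ref{thm:stretch} is unnecessary up to scale.
That is the Rectangular Peg Problem for continuous curves, and we do not solve it, even for squares.
Nor do our theorems contain Theorem \ref{thm:GL} or \cite{AI1}: they remove the regularity hypothesis at the price of changing the quantity that is prescribed.
The limitation is the bound on the speed, which forces the angle to decay as the radius grows.

\section{The punctured plane.}
\label{sec:puncture}

Throughout this section, $\gamma$ is a smooth Jordan curve enclosing the origin, and $(x_0,\alpha,\beta)$ is a profile in which $\alpha$ and $\beta$ are smooth functions of $x^2$.
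Put $d=\min_{z\in\gamma}|z|$.
Fix $0<\delta<d$ and $X>x_0$ with $\gamma\subset\{|z|<X\}$, and assume that
\begin{equation}
\label{e:speed}
x\,\alpha(x),\ x\,\beta(x)<2(d-\delta)\qquad\text{for }0\le x\le X.
\end{equation}

\subsection{The symplectic form.}
Choose a smooth function $J\colon\bC^*\to(0,1]$ which depends only on $|z|$, equals $1$ for $|z|\ge\delta$, and equals $|z|^2$ near the origin.
Equip $\bC^*$ with the form $\omega=\omega_{\rm std}/J$.
In polar coordinates $\omega=dp\wedge d\varphi$, where $p$ is a function of $|z|$ with derivative $|z|/J$.
As $|z|$ runs over $(0,\infty)$, $p$ runs over $\bR$, so $(\varphi,p)$ identifies $\bC^*$ with $T^*S^1$.

Fix the additive constant in $p$ by requiring $\int_\gamma p\,d\varphi=0$.
Then $\gamma$ is an exact, embedded, essential circle in $T^*S^1$, and hence is Hamiltonian isotopic to the zero section.
The same follows for
\[
L=\gamma\times\gamma\subset\bC^*\times\bC^*=T^*T^2.
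\]
The swap $\sigma$ is the cotangent lift of the map exchanging the two coordinates of $T^2$.
Its fixed set is the diagonal $\Delta=\{z=w\}$.

\subsection{Hamiltonians.}
For $(z,w)\in\bC^*\times\bC^*$, write
\[
m=\frac{z+w}2,\qquad v=\frac{z-w}2,\qquad H=|v|^2,\qquad \mu=p(z)+p(w).
\]
The flow of $\mu$ is $(\dot z,\dot w)=\pm(iz,iw)$, and the flow of $H$ is
\begin{equation}
\label{e:flow}
\dot z=\pm\, iJ(z)\,v,\qquad \dot w=\mp\, iJ(w)\,v.
\end{equation}
The sign is a convention which we fix in Section \ref{sec:sheaves}; nothing here depends on it.
Since $H$ is invariant under rotation, $H$ and $\mu$ Poisson commute.
Where $J(z)=J(w)=1$, the flow \eqref{e:flow} turns the chord rigidly about $m$ at unit angular speed.

Define
\[
U=\{(z,w):|v|<x_0,\ \ |v|+\delta<|m|<X\}.
\]
This set is open and $\sigma$-invariant.
It is connected, because shrinking $v$ retracts it to an annulus in $\Delta$.

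Choose smooth, compactly supported functions $h,b\colon[0,\infty)\to\bR$ with $h\ge0$, $h(0)=0$, $-1\le h'\le\pi$, and
\[
h'(x^2)=\alpha(x)+\beta(x),\qquad b'(x^2)=\beta(x)\qquad\text{for }0\le x\le X.
\]
Put $a=h-b$.
Take $T$ so large that $|\mu|<T$ on $L\cup U$ and $J\le1/2$ wherever $p\le-T/2$.
Choose a smooth, compactly supported function $f\colon\bR\to[0,1]$ which equals $1$ on $[-T,T]$, is non-increasing on $[T,\infty)$, and satisfies $|f'|\cdot\max h\le1/2$.
Set
\[
G=f(\mu)\,h(H),\qquad G_a=f(\mu)\,a(H),\qquad G_b=f(\mu)\,b(H).
\]
These Hamiltonians have compact support.
Indeed, if $H$ and $|\mu|$ are bounded, then $p(z)$ and $p(w)$ are bounded above, and therefore also below.
Let $\chi_t$ be the flow of $G$, and let $\phi$ and $\psi$ be the time-$1$ maps of $G_a$ and $G_b$.
The three flows commute, so $\chi_1=\psi\circ\phi$.
Note that $G\ge0$ and that $G$ vanishes on $\Delta$.

\begin{lem}[Half turn]
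\label{lem:halfturn}
If $0\le t<1$ and $\chi_t(y)=\sigma(y)$, then $y\in\Delta$.
Moreover, $\chi_1=\sigma$ on $U$.
\end{lem}

\begin{proof}
Along the flow of $G$ we have $\dot v=\pm i\Omega v$, where
\[
\Omega=f(\mu)\,h'(H)\,\frac{J(z)+J(w)}2+f'(\mu)\,h(H).
\]
We claim that $|\Omega|\le\pi$.
Certainly $\Omega\ge-3/2$.
If $\mu\ge-T$, then $f'(\mu)\le0$, so $\Omega\le\pi$.
If $\mu<-T$, then one of $J(z)$, $J(w)$ is at most $1/2$, so $\Omega\le3\pi/4+1/2<\pi$.
Thus $v$ turns through an angle less than $\pi$ in time $t<1$.
It can then equal the negative of its initial value only if it is zero.

On $U$ we have $J(z)=J(w)=1$, $f(\mu)=1$, and $h'(H)=\pi$.
So the flow preserves $U$ and turns each chord there about its midpoint at angular speed $\pi$.
\end{proof}

\subsection{Trajectories and rectangles.}

\begin{lem}[Trajectories avoid the puncture]
\label{lem:avoid}
Suppose that a time-$1$ trajectory of $G_a$ or of $G_b$ has both ends on $L$ and at least one end outside $U$.
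Then its ends are the diagonals of a rectangle inscribed in $\gamma$.
The radius $x$ and center $m$ of this rectangle satisfy $x\ge x_0$ or $|m|\le x+\delta$, and its angle is $\alpha(x)$ or $\beta(x)$, respectively for $G_a$ or $G_b$.
\end{lem}

\begin{proof}
We treat $G_a$; the other case is the same.
The functions $\mu$ and $x=|v|$ are constant along the trajectory, with $|\mu|<T$ and $x<X$.
So the trajectory follows \eqref{e:flow} for time $\alpha(x)$.
Since $J\le1$, each of $z$ and $w$ travels a Euclidean distance at most $x\,\alpha(x)$.
A path from $\gamma$ to $\gamma$ that meets $\{|z|\le\delta\}$ has length at least $2(d-\delta)$.
By \eqref{e:speed}, neither point enters that disc, and the chord turns rigidly through the angle $\alpha(x)\in(0,\pi)$.

We have $x>0$, because $L\cap\Delta\subset U$.
Hence the two ends are the diagonals of a rectangle.
Finally, $|m|<X$, so an end can lie outside $U$ only if $x\ge x_0$ or $|m|\le x+\delta$.
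\end{proof}

\section{The swap and the half turn.}
\label{sec:sheaves}

This section supplies a trajectory as in Lemma \ref{lem:avoid}.
Write $N=T^2$.

\begin{prop}[Intersections outside $U$]
\label{prop:main}
Let $G\ge0$ be a compactly supported Hamiltonian on $T^*N$ which vanishes on $\Delta$, and let $\chi_t$ be its flow.
Suppose that
\begin{enumerate}
\item
for $0\le t<1$, the equation $\chi_t(y)=\sigma(y)$ holds only when $y\in\Delta$, and
\item
$\chi_1=\sigma$ on a connected open set $U$ which meets $\Delta$.
\end{enumerate}
Let $L_1,L_2\subset T^*N$ be Hamiltonian isotopic to the zero section.
Then there is a point $y\in L_1\setminus U$ such that $\sigma(y)\in L_2$ or $\chi_1(y)\in L_2$.
\end{prop}

\subsection{Sheaves and Hamiltonian flows.}
Let $\bk=\mathbb F_2$.
By a {\em sheaf} we mean an object of the locally bounded derived category of sheaves of $\bk$-vector spaces.
We follow the notation of \cite{KS}.
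Thus $\bk_Z$ is the constant sheaf on a closed set $Z$, and $\MS(F)$ is the microsupport of $F$.
We write $\dMS(F)$ for the part of $\MS(F)$ off the zero section.

Let $V$ be a manifold.
Let $\widehat G_t$, $t\in\bR$, be a Hamiltonian on the complement of the zero section in $T^*V$, positively homogeneous of degree one, with complete flow $\Phi_t$.
Call a sheaf $\cF$ on $V\times\bR$ a {\em $\widehat G$-family} if every point of $\dMS(\cF)$ has the form
\begin{equation}
\label{e:movie}
\bigl(\zeta;\,t,\,\widehat G_t(\zeta)\,dt\bigr),\qquad \zeta\in T^*V\text{ non-zero}.
\end{equation}
Write $\cF_t$ for its restriction to $V\times\{t\}$.
We choose the sign in Hamilton's equations so that the next theorem holds with a plus sign in \eqref{e:movie}; this is opposite to the choice in \cite{GKS}.

\begin{thm}[{\cite[Theorem 3.7 and Proposition 3.12]{GKS}}]
\label{thm:GKS}
For each $t$, the functor $\cF\mapsto\cF_t$ is an equivalence from the full subcategory of $\widehat G$-families to the category of sheaves on $V$.
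A family satisfies $\dMS(\cF_t)=\Phi_t(\dMS(\cF_0))$, and only covectors $\zeta\in\dMS(\cF_t)$ occur in \eqref{e:movie}.
\end{thm}

\noindent
Microlocally, the passage from $\cF_0$ to $\cF_t$ is a quantized contact transformation.
In particular, it preserves the property of being simple along a smooth Lagrangian \cite[Section 7.5]{KS}.

We apply this with $M=N\times N$ and $V=M\times\bR$, writing $(q,s;\xi,\tau)$ for the points of $T^*V$.
For a sheaf $F$ on $V$, put
\[
\ms(F)=\{(q,\xi/\tau):(q,s;\xi,\tau)\in\MS(F),\ \tau>0\}\subset T^*M.
\]
A compactly supported Hamiltonian $E_t$ on $T^*M$ has the homogeneous lift $\tau E_t(q,\xi/\tau)$, which extends by zero near $\{\tau=0\}$.
The lifted flow is complete, preserves $\tau$, and covers the flow of $E_t$ \cite[Proposition A.6]{GKS}.
So for a family $\cF$ of the lift, the flow of $E_t$ carries $\ms(\cF_0)$ to $\ms(\cF_t)$.

Suppose in addition that $s$ is bounded on $\MS(\cF_0)\cap\{\tau\ne0\}$.
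Then the $dt$-component of $\MS(\cF)$ vanishes for $|s|\gg0$ and $t$ in a bounded interval.
By \cite[Proposition 5.4.5]{KS},
\begin{equation}
\label{e:far}
\cF_1\cong\cF_0\quad\text{over }\{|s|\gg0\}.
\end{equation}

\subsection{The two kernels.}
Let $A\subset M$ be the diagonal, and let $B\subset M$ be the graph of the map exchanging the coordinates of $N$.
These tori meet cleanly in a circle $D$, which has codimension one in each.
Identify $T^*M$ with $T^*N\times T^*N$, reversing the sign of covectors in the first factor.
The conormal bundles of $A$ and $B$ become the graphs of the identity and of $\sigma$.
Put
\[
K_0=\bk_{A\times[0,\infty)},\qquad P_\epsilon=\bk_{B\times[-\epsilon,\infty)}\quad(\epsilon\ge0),\qquad P=P_0.
\]
For every $\epsilon\ge0$, the Thom isomorphism gives
\begin{equation}
\label{e:thom}
\Hom(P_\epsilon,K_0[1])=H^1_{D\times[0,\infty)}(A\times[0,\infty);\bk)\cong H^0(D;\bk)=\bk,
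\end{equation}
compatibly with the maps $P_\epsilon\to P_{\epsilon'}$ for $\epsilon>\epsilon'$.
Let $u_0\colon P\to K_0[1]$ be the non-zero element.

Choose a compactly supported function $\eta\ge0$ on $T^*N$ equal to $1$ near the support of $G$.
Choose a smooth non-decreasing function $\kappa\colon\bR\to[0,1]$ with $\kappa(0)=0$ and $\kappa(1)=1$.
Let $\widehat G_t$ be the lift of $\kappa'(t)\,\eta(y_1)\,G(y_2)$.
Let $\cK$ be the $\widehat G$-family that starts at $K_0$, and write $K_t=\cK_t$.

The microsupport of $K_t$ lies in $\{\tau\ge0\}$.
Its intersection with $\{\tau=1\}$ is a Legendrian which projects diffeomorphically onto the graph of $\chi_{\kappa(t)}$.
Write $s_t(y)$ for the $s$-coordinate of its point over $(y,\chi_{\kappa(t)}(y))$.
The functions $s_t$ are uniformly bounded.
Since $G$ and $dG$ vanish on $\Delta$, we have $s_t=0$ on $\Delta$.
The Legendrian of $P_\epsilon$ lies over the graph of $\sigma$ at the constant height $s=-\epsilon$.

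\begin{lem}[Extending the morphism]
\label{lem:extend}
There is a morphism $\widetilde u\colon P\boxtimes\bk_\bR\to\cK[1]$ whose restriction to $t=0$ is $u_0$.
\end{lem}

\begin{proof}
Call $\epsilon>0$ {\em good} if $s_1(y)\ne-\epsilon$ whenever $\chi_1(y)=\sigma(y)$.
Almost every $\epsilon$ is good.
To see this, take local coordinates $q=(q',q'')$ on $M$ with $B=\{q''=0\}$.
On the Legendrian of $K_1$ we have $ds=-\xi\,dq$, so
\[
d(s+\xi''\cdot q'')=-\xi'\,dq'+q''\,d\xi''.
\]
Hence the points lying over the conormal bundle of $B$ are critical points of $s+\xi''\cdot q''$, with critical value $s$.
Sard's theorem now applies.

Fix a good $\epsilon$.
For every $t$, the sets $\MS(K_t)$ and $\MS(P_\epsilon)$ are disjoint in $\{\tau>0\}$.
When $\kappa(t)<1$, this follows from hypothesis (1) and the vanishing of $s_t$ on $\Delta$.
When $\kappa(t)=1$, it holds because $\epsilon$ is good.
The set of pairs $(\zeta,t)$ in the support of $\widehat G$ with $\zeta\in\dMS(K_t)$ lies in $\{\tau>0\}$ and is compact modulo scaling.
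So there is a smooth function $g(\zeta,t)$, homogeneous of degree zero and compactly supported modulo scaling, which equals $1$ on this set and vanishes for $\zeta\in\dMS(P_\epsilon)$.

Both $\cK$ and $P_\epsilon\boxtimes\bk_\bR$ are $g\widehat G$-families.
By Theorem \ref{thm:GKS}, restriction to $t=0$ is therefore an isomorphism
\[
\Hom(P_\epsilon\boxtimes\bk_\bR,\cK[1])\cong\Hom(P_\epsilon,K_0[1])=\bk.
\]
Take good values $\epsilon_n$ decreasing to $0$.
By \eqref{e:thom}, the non-zero elements of the groups on the left form a compatible sequence.
The sheaf $P\boxtimes\bk_\bR$ is the direct limit of the sheaves $P_{\epsilon_n}\boxtimes\bk_\bR$.
By the Milnor exact sequence, the compatible sequence comes from a morphism $\widetilde u$.
Its restriction to $t=0$ is non-zero, and so equals $u_0$.
\end{proof}

\subsection{Cancellation over $U$.}
Let $u_1\colon P\to K_1[1]$ be the restriction of $\widetilde u$ to $t=1$, and let $C$ be its cone.

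\begin{lem}[The cone vanishes over $U$]
\label{lem:cone}
The set $\ms(C)$ is contained in
\[
\{(y,\sigma(y)):y\notin U\}\cup\{(y,\chi_1(y)):y\notin U\}.
\]
\end{lem}

\begin{proof}
We have $\MS(C)\subset\MS(P)\cup\MS(K_1)$.
The form $\xi\,dq$ vanishes on the conormal bundle of $B$, so $s_1$ is locally constant on $U$ by hypothesis (2).
As $U$ is connected and meets $\Delta$, it follows that $s_1=0$ on $U$.
Thus, in the open subset of $\{\tau>0\}$ lying over $U\times T^*N$, the microsupports of $P$ and $K_1$ equal the same connected Lagrangian submanifold $\Lambda$.
It is an open subset of the conormal bundle of $Z=B\times\{0\}$.
We must show that $\MS(C)$ misses $\Lambda$.
By the involutivity theorem \cite[Proposition 6.5.2 and Theorem 6.5.4]{KS}, $\MS(C)\cap\Lambda$ is either empty or all of $\Lambda$.
So it suffices to check a single point.

Take $\zeta\in\Lambda$ lying over $(y,y)$ with $y\in U\cap\Delta$, and work in the microlocal category $D(V;\zeta)$.
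Morphisms there are computed by the stalk of $\mu hom$ at $\zeta$ \cite[Theorem 6.1.2]{KS}.
Both $P$ and $K_1$ are simple along $\Lambda$, so each is isomorphic in $D(V;\zeta)$ to a shift of $\bk_Z$ \cite[Proposition 6.6.1]{KS}.
The stalk of $\mu hom(\bk_Z,\bk_Z)$ is $\bk$ in degree zero.
Hence $u_1$ is either zero or invertible in $D(V;\zeta)$.
We rule out the first possibility in two steps.

First, $u_0$ factors through $u_1$.
Since $G\ge0$ and $\tau\ge0$, the $dt$-component of $\MS(\cK)$ is non-negative.
Let $K_{[0,1]}$ denote the direct image on $V$ of $\cK|_{V\times[0,1]}$.
By the microlocal cut-off lemma \cite[Proposition 5.2.3]{KS}, the restriction $K_{[0,1]}\to K_1$ is an isomorphism; this is the continuation property of \cite[Section 4]{GKS}.
The morphism $\widetilde u$ gives a morphism $P\to K_{[0,1]}[1]$ whose restrictions to the two ends are $u_0$ and $u_1$.
The factorization follows.

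Second, $u_0$ is non-zero in $D(V;\zeta)$.
Near a point of $D$, choose coordinates in which $A=\{q_2=q_3=0\}$ and $B=\{q_1=q_3=0\}$.
Then
\[
P=\bk_{\{q_1=0\}}\boxtimes F,\qquad K_0=\bk_{\{q_2=0\}}\boxtimes F,\qquad F=\bk_{\{q_3=0,\ s\ge0\}},
\]
where the first factors live on the $(q_1,q_2)$-plane.
For the two coordinate axes of the plane, $\mu hom$ is a skyscraper $\bk[-1]$ at the origin of $T^*\bR^2$.
Also, $\mu hom(F,F)$ is the constant sheaf on $\MS(F)$.
Thus $\mu hom(P,K_0)[1]$ is the rank-one constant sheaf on the connected set $\MS(P)\cap\MS(K_0)$, which contains $\zeta$.
Its global sections are $\Hom(P,K_0[1])$, so $u_0$ is nowhere zero on this set.

It follows that $u_1$ is invertible in $D(V;\zeta)$, that is, $\zeta\notin\MS(C)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Suppose that no such point $y$ exists.
By Lemma \ref{lem:cone}, $\ms(C)$ is disjoint from $L_1\times L_2$.
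Choose a compactly supported Hamiltonian isotopy of $T^*M$ that carries $L_1\times L_2$ to the zero section.
Theorem \ref{thm:GKS} carries $C$ along it to a sheaf $C'$.
The microsupport of $C'$ lies in $\{\tau\ge0\}$, and $\ms(C')$ misses the zero section.
So $\MS(C')$ contains no covector with $\xi=0$ and $\tau\ne0$.

Since $M$ is compact, the direct image of $C'$ on the $s$-axis has microsupport in the zero section \cite[Proposition 5.4.4]{KS}.
Hence $R\Gamma(M\times\{s\};C')$ is independent of $s$.
We compute it at both ends using \eqref{e:far}, which applies to both of our isotopies.
For $s\ll0$, it vanishes.
For $s\gg0$, it is the cone of a morphism
\[
R\Gamma(B;\bk)\longrightarrow R\Gamma(A;\bk)[1].
\]
The target has non-zero cohomology in degree $-1$ and the source does not.
This cone is therefore non-zero, a contradiction.
\end{proof}

\section{Inscriptions.}
\label{sec:inscriptions}

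We first combine the two previous sections.

\begin{prop}[Smooth curves]
\label{prop:smooth}
Under the assumptions of Section \ref{sec:puncture}, $\gamma$ inscribes a rectangle of radius $x$, center $m$, and angle $\alpha(x)$ or $\beta(x)$, such that $x\ge x_0$ or $|m|\le x+\delta$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:halfturn}, we may apply Proposition \ref{prop:main} with $L_1=L$ and $L_2=\psi(L)$.
We obtain $y\in L\setminus U$ such that $\chi_1(y)$ or $\sigma(y)$ lies in $\psi(L)$.
In the first case $\phi(y)\in L$, so the trajectory of $G_a$ that starts at $y$ ends on $L$.
In the second case, the trajectory of $G_b$ that ends at $\sigma(y)\in L\setminus U$ starts on $L$.
Lemma \ref{lem:avoid} applies in either case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Translate so that $c=0$, and fix $X>x_0$ with $K\subset\{|z|<X-1\}$.
Let $W$ be the component of $\bC\setminus K$ containing $0$.
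Take a smooth approximation to $\mathrm{dist}(\cdot,K)$ and a small positive regular value.
The component of the superlevel set that contains $0$ is a compact surface in $W$, and its outer boundary is a smooth Jordan curve which encloses $0$ and lies close to $K$.
After a slight dilation, we obtain smooth Jordan curves $\gamma_n\subset\{|z|<X\}$ enclosing $0$, such that
\[
\max_{z\in\gamma_n}\mathrm{dist}(z,K)\longrightarrow0\qquad\text{and}\qquad d_n:=\min_{z\in\gamma_n}|z|>r.
\]
Choose $0<\delta_n<d_n-r$ with $\delta_n\to0$.

Only the values of $\alpha$ and $\beta$ on $[0,X]$ matter, so replace both by constants on $[X,\infty)$.
Approximate $\alpha$ uniformly by smooth functions of $x^2$.
Do the same for $\pi-\alpha-\beta$, using non-negative functions that vanish on $[0,x_0]$.
This gives smooth profiles $(x_0,\alpha_n,\beta_n)$ converging uniformly to the given one.
Since $2(d_n-\delta_n)>2r$, we may arrange that each satisfies \eqref{e:speed} for $\gamma_n$ and $\delta_n$.

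Proposition \ref{prop:smooth} gives a rectangle on $\gamma_n$ of radius $x_n$ and center $m_n$, with $x_n\ge x_0$ or $|m_n|\le x_n+\delta_n$.
In the latter case $r<|m_n|+x_n\le2x_n+\delta_n$.
So the radii are bounded away from $0$.
Pass to a subsequence along which the vertices converge and the same alternatives hold.
The limit has its vertices on $K$, radius $x>0$, and angle $\alpha(x)$ or $\beta(x)$ in $(0,\pi)$.
It is therefore a non-degenerate rectangle, and either $x\ge x_0$ or its center lies within $x$ of $0$.
\end{proof}

The second alternative in Theorem \ref{thm:profile} is excluded by the following observation.

\begin{lem}[A vertex is nearby]
\label{lem:vertex}
Let $Q$ be a rectangle of radius $x$ and angle $\theta\le\pi/2$.
Every point of the closed disc circumscribed about $Q$ lies within $x\cdot\max\{1,(\pi-\theta)/2\}$ of a vertex.
\end{lem}

\begin{proof}
The point lies on a radius of the disc whose outer end is within $x(\pi-\theta)/2$ of some vertex.
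The inner end is at distance $x$ from that vertex, and distance is a convex function along the radius.
\end{proof}

In the remaining proofs, $c$ is the center of an open disc of radius $r$ inside $\gamma$, so no vertex is closer than $r$ to $c$.
In particular, the disc circumscribed about an inscribed square of radius less than $r$ does not contain $c$.

\begin{proof}[Proof of Theorem \ref{thm:area}]
Put $x_0=\sqrt{S/2}\le r$, and let
\[
\alpha(x)=\beta(x)=
\begin{cases}
\pi/2, & x\le x_0,\\
\arcsin(x_0^2/x^2), & x\ge x_0.
\end{cases}
\]
For $x\ge x_0$ we have $x\,\alpha(x)\le\frac\pi2x_0^2/x$, so the speed is $\frac\pi2x_0<2r$.
Theorem \ref{thm:profile} gives an inscribed rectangle of some radius $x$.
If $x<x_0$, it would be a square of radius less than $r$ whose circumscribed disc contains $c$, which is impossible.
So $x\ge x_0$, and its area is $2x^2\sin\alpha(x)=S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stretch}]
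Let $x_0$ be the radius of $Q$, so that its sides are $\ell_1=2x_0\sin(\theta/2)$ and $\ell_2=2x_0\cos(\theta/2)$.
Put $\alpha=\theta$ and $\beta=\pi-\theta$ on $[0,x_0]$, and
\[
\alpha(x)=2\arcsin\frac{\ell_1}{2x},\qquad\beta(x)=2\arcsin\frac{\ell_2}{2x}\qquad\text{for }x\ge x_0.
\]
The functions $x\,\alpha(x)$ and $x\,\beta(x)$ decrease on $[x_0,\infty)$, so this is a profile of speed $x_0(\pi-\theta)\le2r$.
Theorem \ref{thm:profile} gives an inscribed rectangle of some radius $x$.
If $x<x_0$, then Lemma \ref{lem:vertex} would place a vertex closer than $r$ to $c$.
So $x\ge x_0$.
The rectangle has a side of length $\ell_1$ or $\ell_2$, and its diagonal is at least as long as that of $Q$.
It is therefore congruent to a stretch of $Q$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Write $R=\rad(\gamma)$, and note that every inscribed rectangle has radius at most $R$.

For (1), suppose that $\gamma$ inscribes no $\theta$-rectangle.
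Fix $0<x_0\le r$ and a small $\epsilon>0$.
Let $\alpha=\beta$ equal $\pi/2$ on $[0,x_0]$, be linear on $[x_0,x_0+\epsilon]$, and equal $\min\{\theta,2r/x\}$ for $x\ge x_0+\epsilon$.
The speed is at most $2r$, and $\alpha=\theta$ for $x_0+\epsilon\le x\le R$.
So the rectangle given by Theorem \ref{thm:profile} has radius in $[x_0,x_0+\epsilon]$ and angle in $[\theta,\pi/2]$.
Let $\epsilon\to0$ and pass to a limit.

For (2), take $x_0=R$, $\alpha(x)=\theta\cdot\min\{1,R/x\}$, and $\beta(x)=(\pi-\theta)\cdot\min\{1,R/x\}$.
The speed is $R\cdot\max\{\theta,\pi-\theta\}\le2r$.
The rectangle given by Theorem \ref{thm:profile} has radius at most $R$, so it is a $\theta$-rectangle.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI1}
T.~Asano and Y.~Ike, \emph{The rectifiable rectangular peg problem}, arXiv:2412.21057.

\bibitem{AI2}
T.~Asano and Y.~Ike, \emph{Liouville regular Jordan curves}, arXiv:2609.11598.

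\bibitem{GL1}
J.~E.~Greene and A.~Lobb, \emph{The rectangular peg problem}, Ann. of Math. (2) \textbf{194} (2021), 509--517.

\bibitem{GL2}
J.~E.~Greene and A.~Lobb, \emph{Cyclic quadrilaterals and smooth Jordan curves}, Invent. Math. \textbf{234} (2023), 931--935.

\bibitem{GL3}
J.~E.~Greene and A.~Lobb, \emph{Floer homology and square pegs}, arXiv:2404.05179.

\bibitem{GL4}
J.~E.~Greene and A.~Lobb, \emph{Jordan curves inscribe a positive measure of rectangles}, arXiv:2604.17116.

\bibitem{GKS}
S.~Guillermou, M.~Kashiwara, and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012), 201--245.

\bibitem{hugelmeyer}
C.~Hugelmeyer, \emph{A solution to the periodic square peg problem}, arXiv:2407.20412.

\bibitem{KS}
M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss., vol.~292, Springer, Berlin, 1990.

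\bibitem{LP}
X.~Li and Y.~Pan, \emph{Rectangular pegs on Jordan curves of finite $p$-variation}, arXiv:2609.04918.

\bibitem{matschke}
B.~Matschke, \emph{A survey on the square peg problem}, Notices Amer. Math. Soc. \textbf{61} (2014), 346--352.

\bibitem{meyerson}
M.~D.~Meyerson, \emph{Balancing acts}, Topology Proc. \textbf{6} (1981), 59--75.

\bibitem{MV}
U.~Morales-Fuentes and C.~Villanueva-Segovia, \emph{Plane separating continua inscribe rectangles}, arXiv:2609.25574.

\bibitem{schwartz}
R.~E.~Schwartz, \emph{A trichotomy for rectangles inscribed in Jordan loops}, Geom. Dedicata \textbf{208} (2020), 177--196.

\bibitem{tamarkin}
D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.

\end{thebibliography}

\end{document}
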